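\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{basic}{Basic Lemma}
\def\bbg{\mathbb G}\def\bbu{\mathbb U}\def\bbx{\mathbb X}\def\bbh{\mathbb H}
\def\acal{\mathcal A}\def\lcal{\mathcal L}\def\pcal{\mathcal P}\def\mcal{\mathcal M}
\def\tcal{\mathcal T}\def\rcal{\mathcal R}\def\ocal{\mathcal O}\def\dcal{\mathcal D}
\def\GL{{\rm GL}}\def\SL{{\rm SL}}\def\Ad{{\rm Ad}}\def\Hom{{\rm Hom}}

\begin{document}

\title{Superrigidity in positive characteristic for arbitrary linear targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the finite dimensional representations, in characteristic $p$, of higher rank arithmetic groups over global fields of characteristic $p$. Up to a factor with finite image they are algebraic, once scalars are restricted along a power of Frobenius. We also prove the superrigidity theorems of Margulis and Zimmer in every positive characteristic, with no hypothesis on the Zariski closure of the image or on the algebraic hull.
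\end{abstract}

\maketitle

\section{Introduction}

The superrigidity theorem of Margulis~\cite{Mar} describes every finite dimensional representation of a higher rank arithmetic group over a number field: it is algebraic on a subgroup of finite index. Over function fields only part of this description is known. Margulis and Venkataramana~\cite{Mar,Ve} treat homomorphisms with Zariski dense image in an adjoint simple group, and this accounts for the irreducible representations. How these can be glued together has, to our knowledge, remained undetermined. The same gap is present in Zimmer's cocycle superrigidity~\cite{Zi}, whose version for arbitrary targets, due to Fisher and Margulis~\cite{FM}, is a theorem in characteristic zero.

The proofs in characteristic zero show that the Zariski closure of the image has no unipotent radical. In characteristic $p$ this is false, because the ground field has derivations. Unipotent radicals of arbitrarily large nilpotency class occur, so the task is to identify them rather than to exclude them.

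For groups of rational points over a field, Borel and Tits~\cite[8.18--8.19]{BT} observed this phenomenon and conjectured that it is always explained by a homomorphism from the field to a finite dimensional algebra; see~\cite{Se,Rap,RR} for results in this direction. The work closest to ours is that of Rapinchuk~\cite{Rap} and of Boyarchenko and Rapinchuk~\cite{BR}. They study elementary subgroups of Chevalley groups of rank at least two over rings, the latter in positive characteristic. Like the argument of Bass, Milnor and Serre~\cite{BMS} before them, they start from the root subgroups of the discrete group. A cocompact lattice has no such subgroups.

An example shows what form the answer must take. Let $\Gamma=\SL_d(\mathbb F_p[t])$ with $d\geq3$, and put
\[
\rho(\gamma)=\begin{pmatrix}\gamma&d\gamma/dt\\0&\gamma\end{pmatrix}.
\]
This is a representation, and the Zariski closure of its image is $\SL_d\ltimes\mathfrak{sl}_d$. Since $d/dt$ is linear over $\mathbb F_p(t^p)$, the map $\rho$ becomes algebraic when $\SL_d$ is regarded as a group over that subfield. We shall prove that nothing worse ever happens.

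Let $K$ be a global field of characteristic $p>0$, and let $\bbg$ be a connected, simply connected, absolutely almost simple $K$-group. Let $S$ be a finite set of places with $\sum_{v\in S}{\rm rank}_{K_v}\bbg\geq2$, and let $\Gamma\subset\bbg(K)$ be commensurable with $\bbg(\ocal_S)$. If $q$ is a power of $p$, then $\bbg(K)$ is the group of $K^q$-points of the Weil restriction $\rcal_{K/K^q}(\bbg)$. Let $\Omega$ be an algebraically closed field of characteristic $p$. We call a representation of $\bbg(K)$ over $\Omega$ {\em standard} if it has the form
\[
g\mapsto\sigma\bigl(\tau_1(g),\ldots,\tau_m(g)\bigr),
\]
where $\tau_i:K^q\to\Omega$ are field embeddings and $\sigma$ is a rational representation of $\prod_i\rcal_{K/K^q}(\bbg)\times_{\tau_i}\Omega$. The same definition applies over a local field.

\begin{thm}[Arithmetic groups]\label{t:arith}
Let $\rho:\Gamma\to\GL_n(\Omega)$ be any homomorphism. Then $\rho(\gamma)=\pi(\gamma)\kappa(\gamma)$, where $\pi$ is a standard representation of $\bbg(K)$, and $\kappa$ is a representation of $\Gamma$ whose image is finite and commutes with the image of $\pi$.
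\end{thm}

There is no restriction on $p$, on the type of $\bbg$, or on its $K$-rank. In particular we obtain the following for anisotropic groups, which lie outside the scope of the conjecture in~\cite{BT}.

\begin{cor}
Let $\bbg$ be as above, possibly $K$-anisotropic. Every homomorphism $\rho:\bbg(K)\to\GL_n(\Omega)$ agrees with a standard representation on a subgroup of finite index.
\end{cor}

\begin{proof}
Choose $S$ as above. By Theorem~\ref{t:arith}, $\rho$ agrees with a standard $\pi$ on some $S$-arithmetic group $\Gamma$. We may assume that the Zariski closure $H$ of $\pi(\Gamma)$ is connected. Every $g\in\bbg(K)$ commensurates $\Gamma$. Hence $\pi(g)$ normalizes $H$, and $\kappa(g)=\pi(g)^{-1}\rho(g)$ centralizes $H$. So $N=\pi^{-1}(H)$ is normal in $\bbg(K)$, and $\kappa|_N$ is a homomorphism which is trivial on $\Gamma$. In a finite index subgroup of $\bbg(K)$, noncentral normal subgroups have finite index~\cite[Ch.~VIII, \S2]{Mar}. Apply this to $N$ and then to $\ker(\kappa|_N)$.
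\end{proof}

Theorem~\ref{t:arith} comes from a local statement. Let $\tcal$ be a finite set. For $v\in\tcal$, let $k_v$ be a local field of characteristic $p$, and let $\bbg_v$ be a connected, simply connected, absolutely almost simple, isotropic $k_v$-group. Put
\[
G_v=\bbg_v(k_v),\qquad G=\prod_{v\in\tcal}G_v,
\]
and assume $\sum_v{\rm rank}_{k_v}\bbg_v\geq2$. A lattice $\Gamma\subset G$ is irreducible if $G_v\Gamma$ is dense in $G$ for all $v$. Let $F$ be a local field of characteristic $p$, and let $\acal$ be a finite dimensional associative $F$-algebra, for instance a matrix algebra.

\begin{thm}[Lattices]\label{t:lattice}
Let $\Gamma\subset G$ be an irreducible lattice and let $\rho:\Gamma\to\acal^\times$ be any homomorphism. Then $\rho(\gamma)=\pi(\gamma)\kappa(\gamma)$, where $\pi:G\to\acal^\times$ is a continuous homomorphism, and $\kappa:\Gamma\to\acal^\times$ is a homomorphism whose image is bounded and commutes with $\pi(G)$.
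\end{thm}

\begin{thm}[Cocycles]\label{t:cocycle}
Suppose every $\bbg_v$ has $k_v$-rank at least two. Let $G$ act ergodically on a standard probability space $(X,m)$, preserving $m$. Let $c:G\times X\to\acal^\times$ be a Borel cocycle with $\log^+\|c(g,\cdot)\|\in L^1(m)$ for all $g$. Then $c$ is cohomologous to a cocycle $\pi(g)\kappa(g,x)$, where $\pi:G\to\acal^\times$ is a continuous homomorphism, and $\kappa$ is a cocycle with values in a compact subgroup which centralizes $\pi(G)$.
\end{thm}

In both theorems the restriction of $\pi$ to each $G_v$ is standard over the algebraic closure of $F$, by Theorem~\ref{t:local}.

Let us outline the proofs. The algebraic input is an idea of Mohammadi and Salehi Golsefidy. They show~\cite[Prop.~4.1]{MSG} that a subgroup of a unipotent group over a local field $k$, if it is stable under a torus acting with positive weights, is algebraic over some $k^q$. They apply this to the stabilizer of a measure. We apply it to the graph of a representation. As the target field need not be related to $k$, we cannot quote their proposition, and in \S\ref{s:alg} we prove a version of it for functions. In \S\ref{s:local} we pass from a unipotent subgroup to $G_v$ and its finite covers.

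The dynamical input is in \S\ref{s:basic}. Following Margulis, we use the multiplicative ergodic theorem and commuting subgroups to produce finite dimensional spaces of sections. We do not pass to a simple quotient of the target. Instead we regard the Lyapunov projections as idempotents in a finite dimensional algebra on which $G$ acts, and we show that this action is inner. This gives $\pi$ up to a central extension, which is removed by \S\ref{s:local}.

Finally, we note two limits of the method. In Theorem~\ref{t:cocycle} we use property (T), so factors of rank one are excluded. We also do not know how to dispense with integrability there. Neither issue affects Theorems~\ref{t:arith} and~\ref{t:lattice}.

\section{Notation and preliminary lemmas}

Algebraic groups over $\Omega$ are affine and smooth, and are identified with their groups of points. We norm $\acal$ by the operator norm of left multiplication.

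\subsection{The group $G$}
Fix a maximal split torus in each $\bbg_v$. Let $A\subset G$ be the free abelian group generated by the values of the cocharacters of these tori at fixed uniformizers, and let $Z$ be its centralizer. Call $a\in A$ {\em regular} if no relative root of any factor is trivial on $a$. For such $a$, put
\[
U^\pm(a)=\{u\in G: a^{\mp n}ua^{\pm n}\to1\text{ as }n\to+\infty\}.
\]
We use the following facts.
\begin{itemize}
\item[(G1)] Each $G_v$ is perfect, and its proper normal subgroups are central. The groups $U^\pm(a)$ generate $G$, and each is a product of relative root groups. The set $U^-(a)ZU^+(a)$ is open and dense in $G$. See~\cite[Ch.~I, \S\S1.5, 2.3]{Mar}.
\item[(G2)] In a unitary representation of $G$, a vector fixed by $a\in A$ is fixed by every $G_v$ with $a_v\neq1$. See~\cite[Ch.~II, \S3]{Mar}.
\item[(G3)] $G_v$ has a universal topological central extension $\widehat G_v$. This group is perfect, and the kernel of $\widehat G_v\to G_v$ is a quotient of the group of roots of unity in $k_v$, so it is finite of order prime to $p$. Universality means that $\widehat G_v$ maps continuously, over $G_v$, to every locally compact second countable central extension of $G_v$. See~\cite{PR,Pr}.
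\end{itemize}

\subsection{Lattices}\label{s:lat}
Let $\Gamma\subset G$ be an irreducible lattice. Its subgroups of finite index are again irreducible. Given a Borel fundamental domain $\dcal$, write $g=d(g)\gamma(g)$ with $d(g)\in\dcal$ and $\gamma(g)\in\Gamma$.
\begin{itemize}
\item[(L1)] $\Gamma$ is finitely generated and has finite abelianization. See~\cite[Ch.~IX]{Mar}.
\item[(L2)] One can choose $\dcal$ so that, for each $g\in G$, the word length of $\gamma(gx)$ is an integrable function of $x\in\dcal$. See~\cite[\S2]{Sh}, which relies on~\cite{LMR}.
\item[(L3)] If $\bbh$ is an adjoint, absolutely simple $F$-group, then a homomorphism $\Gamma\to\bbh(F)$ with unbounded, Zariski dense image extends to a continuous homomorphism of $G$. See~\cite[Ch.~VII, Thm.~5.6]{Mar} and~\cite{Ve}.
\end{itemize}

\subsection{Slopes}
Let $W$ be a finite dimensional $F$-space and $T\in\GL(W)$. Grouping the eigenvalues by absolute value gives the {\em slope decomposition} $W=\bigoplus_{\psi\in\mathbb R}W^\psi$. The projections are polynomials in $T$. Since $F$ is ultrametric,
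\begin{equation}\label{e:slope}
\|T^nw\|\asymp e^{n\psi}\|w\|\qquad\text{for }w\in W^\psi,\ n\in\mathbb Z.
\end{equation}
We write $W^{>\psi}$ and $W^{<\psi}$ for the obvious partial sums. Part (3) below is a form of Furstenberg's lemma~\cite{Fu}.

\begin{lem}\label{l:slope}
Let $\theta:G\to\GL(W)$ be continuous, let $a$ be regular, and take slopes with respect to $\theta(a)$.
\begin{enumerate}
\item If $u\in U^+(a)$, then $(\theta(u)-1)W^\psi\subset W^{>\psi}$. If $u\in U^-(a)$, then $(\theta(u)-1)W^\psi\subset W^{<\psi}$.
\item If $\theta$ is nontrivial, then $\theta(a)$ has a positive slope.
\item A $G$-invariant probability measure on a Grassmannian of $W$ is supported on the fixed points of $G$.
\end{enumerate}
\end{lem}

\begin{proof}
For $u\in U^+(a)$ we have $\theta(a)^{-n}(\theta(u)-1)\theta(a)^n\to0$. Together with~\eqref{e:slope} this gives the first half of (1), and the second half is symmetric.

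If there is only one slope, then $\theta$ is trivial by (1) and (G1). Since $\det\theta=1$, part (2) follows.

In (3) we may pass to an exterior power and consider $\mathbb P(W)$. By~\eqref{e:slope} and Poincar\'e recurrence, the support lies in $\bigcup_\psi\mathbb P(W^\psi)$. Let $[w]$ be in the support, with $w\in W^\psi$, and let $u\in U^\pm(a)$. The vector $\theta(u)w$ lies in a single slope space, and by (1) its component in $W^\psi$ is $w$. Hence $\theta(u)w=w$, and we conclude by (G1).
\end{proof}

\subsection{Cocycles}\label{s:coc}
Our convention is $c(gh,x)=c(g,hx)c(h,x)$. We call $c$ {\em integrable} if $\log^+\|c(g,\cdot)\|\in L^1$ for every $g$.

Let $c$ be an integrable cocycle with values in $\GL(V)$, where $V$ is a finite dimensional $F$-space, and let $a$ act ergodically. The multiplicative ergodic theorem, see~\cite{Ra} and~\cite[Ch.~V, \S2]{Mar}, gives a measurable decomposition $V=\bigoplus_\chi V^\chi(x)$ such that, for almost every $x$,
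\begin{equation}\label{e:osel}
\|c(a^n,x)y\|=e^{n\chi+o(|n|)}\|y\|\qquad\text{as }n\to\pm\infty,
\end{equation}
uniformly in $y\in V^\chi(x)$. This two-sided growth rate characterizes the vectors of $V^\chi(x)$.

We also need the cocycle reduction lemma~\cite[Lemma 5.2.11]{Zi}. Suppose a locally compact second countable group $L$ acts continuously on a Polish space $Y$ with locally closed orbits. Let $\kappa$ be an $L$-valued cocycle over an ergodic action, and let $\Phi:X\to Y$ be measurable with $\Phi(gx)=\kappa(g,x)\Phi(x)$. Then $\Phi(x)=\xi(x)y$ for some $y\in Y$ and some measurable $\xi:X\to L$. In particular $\xi(gx)^{-1}\kappa(g,x)\xi(x)$ fixes $y$.

\section{An algebraic statement on unipotent groups}\label{s:alg}

In this section $k$ is a local or global field of characteristic $p$, so that $[k:k^q]=q$. An embedding of $k^q$ in $\Omega$ extends uniquely to $k$. Given an embedding $\tau:k\to\Omega$, put
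\[
B(\tau,q)=\Omega\otimes_{\tau,k^q}k.
\]
A {\em jet algebra} is a finite product $B=\prod_iB(\tau_i,q)$, together with the natural homomorphism $f:k\to B$. We call it {\em admissible} if $\tau_i\neq\tau_j^{p^l}$ whenever $i\neq j$ and $l\in\mathbb Z$.

For a smooth affine $k$-variety $\bbx$, the set $\bbx(B)$ is the $\Omega$-variety $\prod_i\rcal_{k/k^q}(\bbx)\times_{\tau_i}\Omega$. It has dimension $\dim\bbx\cdot\dim B$, and it is a connected group if $\bbx$ is one~\cite[\S A.5]{CGP}. We write $f$ also for the map $\bbx(k)\to\bbx(B)$. Thus the standard representations are the maps $\sigma\circ f$. The value of $q$ may always be increased, since $B(\tau,q)$ is a quotient of $B(\tau,pq)$.

Let $\lcal_\tau$ be the space of additive maps $\ell:k\to\Omega$ such that, for some $q$,
\[
\ell(x^qy)=\tau(x)^q\ell(y)\qquad\text{for all }x,y\in k.
\]
For a fixed $q$, these are exactly the linear forms on $B(\tau,q)$ composed with $f$. Distinct embeddings give distinct characters of every $(k^\times)^q$, so the sum $\lcal=\sum_\tau\lcal_\tau$ is direct. The map $\ell\mapsto\ell^p$ is a bijection from $\lcal_\tau$ to $\lcal_{\tau^p}$.

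Let $\pcal(\bbx)$ be the $\Omega$-algebra of functions on $\bbx(k)$ generated by all $\ell\circ\phi$ with $\ell\in\lcal$ and $\phi\in k[\bbx]$. It is closed under $p$-th roots. A map from $\bbx(k)$ to an affine $\Omega$-variety is {\em jet-regular} if its coordinates lie in $\pcal(\bbx)$. For example, $f:\bbx(k)\to\bbx(B)$ is jet-regular.

\begin{prop}[Cf.~\cite{MSG}, Proposition 4.1]\label{p:unip}
Let $\bbu$ be a unipotent $k$-group with an action of $\bbg_m$. Suppose that it has a filtration $\bbu=\bbu_1\supset\bbu_2\supset\cdots\supset\{1\}$ by invariant, smooth, normal $k$-subgroups, such that $\bbu_i/\bbu_{i+1}$ is a vector group on which $t$ acts as the scalar $t^i$. Let $\varphi:\bbu(k)\to\GL_n(\Omega)$ be a homomorphism. Suppose that for each $t\in k^\times$ there is $s_t\in\GL_n(\Omega)$ with
\[
\varphi(t\cdot u)=s_t\varphi(u)s_t^{-1}\qquad\text{for all }u\in\bbu(k).
\]
Then $\varphi$ is jet-regular.
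\end{prop}

We need three lemmas. The first is where the torus creates a linear structure over a subfield; it plays the role of~\cite[Lemmas 4.4 and 4.5]{MSG}.

\begin{lem}\label{l:additive}
Let $\ell:k\to\Omega$ be additive and let $i\geq1$. If the functions $x\mapsto\ell(t^ix)$, $t\in k^\times$, span a finite dimensional space $E$, then $\ell\in\lcal$.
\end{lem}

\begin{proof}
Write $i=qj$ with $q$ a power of $p$ and $p\nmid j$. Let $k_0$ be the subring of $k$ generated by the $j$-th powers. It is infinite, and it is a field because $r^{-1}=r^{j-1}(r^{-1})^j$. For $x\in k$, the polynomial $y\mapsto(x+y)^j$ maps $k_0$ into $k_0$. By interpolation its coefficients lie in $k_0$, and one of them is $jx$. So $k_0=k$, and the $i$-th powers generate the ring $k^q$.

The elements of $E$ are additive. Hence $E$ is stable under rescaling the variable by any element of $k^q$, and we get a ring homomorphism $k^q\to{\rm End}_\Omega(E)$. Decompose $E$ into generalized eigenspaces. Each eigencharacter is the restriction of an embedding $\tau$. If $q'\geq\dim E$ is a power of $p$, then $k^{qq'}$ acts on the corresponding generalized eigenspace by the scalars $\tau$. So that space is contained in $\lcal_\tau$.
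\end{proof}

\begin{lem}\label{l:dense}
If $B$ is admissible, then $f(k)$ is Zariski dense in $B$.
\end{lem}

\begin{proof}
Otherwise the closure of $f(k)$ is a proper closed subgroup of the vector group $B$, so a nonzero additive polynomial vanishes on it. Write this polynomial as $\sum_{i,l}\ell_{il}^{\,p^l}$, where $\ell_{il}$ is a linear form on $B(\tau_i,q)$. The function $(\ell_{il}\circ f)^{p^l}$ lies in the space $\lcal_\tau$ with $\tau=\tau_i^{p^l}$. These embeddings are pairwise distinct, because $B$ is admissible and $k$ is infinite. Hence $\ell_{il}\circ f=0$ for all $i$ and $l$. As $f(k)$ spans $B(\tau_i,q)$, every $\ell_{il}$ is zero, a contradiction.
\end{proof}

\begin{lem}\label{l:formal}
\begin{enumerate}
\item Let $h:\bbx(k)\to Y$ be jet-regular, with $Y$ closed in $\Omega^N$. Then $h=\Phi\circ f$ for some admissible $B$ and some morphism $\Phi:\bbx(B)\to\Omega^N$. If $f(\bbx(k))$ is Zariski dense, then $\Phi$ takes values in $Y$.
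\item Let $j:W\to W'$ be an injective morphism of algebraic groups over $\Omega$, and let $h:\bbx(k)\to W$ be a map. If $j\circ h$ is jet-regular, so is $h$.
\end{enumerate}
\end{lem}

\begin{proof}
The coordinates of $h$ involve finitely many functions $\ell$, and we may assume each lies in some $\lcal_\tau$. From each Frobenius orbit of the embeddings which occur, choose one member of which the others are nonnegative Frobenius powers. For large $q$, these members define an admissible $B$ such that each $\ell$ is a $p^l$-th power of a linear form in $f$. This gives (1).

In (2), $j$ is a purely inseparable isogeny onto a closed subgroup. So every regular function on $W$ has a $p^l$-th power which is pulled back from $W'$. Now recall that $\pcal(\bbx)$ is closed under $p$-th roots.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:unip}]
We show by descending induction on $i$ that $\varphi$ is jet-regular on $\bbu_i(k)$. Assume this for $i+1$, and choose $B$ and $\Phi$ for $\varphi|_{\bbu_{i+1}(k)}$ as in Lemma~\ref{l:formal}(1). For $j=i,i+1$, let $W_j$ be the Zariski closure of
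\[
\{(f(u),\varphi(u)):u\in\bbu_j(k)\}\quad\text{in}\quad\bbu(B)\times\GL_n(\Omega).
\]
The group $W_{i+1}$ is normal in $W_i$. It lies in the graph of $\Phi$, so it projects injectively to $\bbu(B)$. Therefore
\begin{equation}\label{e:inj}
W_i\to\bbu(B)\times W_i/W_{i+1}\quad\text{is injective.}
\end{equation}

By Hilbert's Theorem 90, $\bbu_i(k)/\bbu_{i+1}(k)$ is the $k$-vector space $M=(\bbu_i/\bbu_{i+1})(k)$. We get a homomorphism $h:M\to W_i/W_{i+1}$ with dense image. So $W_i/W_{i+1}$ is commutative and killed by $p$, and it embeds as a closed subgroup in a vector group~\cite[\S B.1]{CGP}. Let $\ell$ be one of the resulting additive coordinates.

The algebraic group $B^\times\times\GL_n(\Omega)$ acts on $\bbu(B)\times\GL_n(\Omega)$, the second factor acting by conjugation. The closed subgroup which stabilizes $W_i$ and $W_{i+1}$ contains all the elements $(f(t),s_t)$. It acts algebraically on $W_i/W_{i+1}$, hence locally finitely on its coordinate ring. Thus the functions $y\mapsto\ell(h(t^iy))$ on $M$ span a finite dimensional space.

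By Lemma~\ref{l:additive}, the restriction of $\ell\circ h$ to each coordinate axis of $M$ belongs to $\lcal$. Since $\ell\circ h$ is additive, it follows that $h$ is jet-regular. Now~\eqref{e:inj} and Lemma~\ref{l:formal}(2) show that $u\mapsto(f(u),\varphi(u))$ is jet-regular on $\bbu_i(k)$.
\end{proof}

\section{Representations of the local groups}\label{s:local}

Fix $v\in\tcal$, and write $k=k_v$ and $\bbg=\bbg_v$ in this section. The following statement is of the kind predicted in~\cite{BT}. We need it for the cover $\widehat G_v$ of (G3).

\begin{thm}\label{t:local}
Every homomorphism $\hat\pi:\widehat G_v\to\GL_n(\Omega)$ factors through a representation $\pi$ of $G_v$. Moreover $\pi=\sigma\circ f$ for a jet algebra $B$ and a morphism of algebraic groups $\sigma:\bbg(B)\to\GL_n(\Omega)$ whose image lies in the Zariski closure of $\pi(G_v)$.
\end{thm}

The lifting of root groups by commutators in the next proof is due to Steinberg~\cite{St}.

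\begin{lem}\label{l:sc}
Let $B$ be a jet algebra and $W$ a connected algebraic group. A surjective morphism $W\to\bbg(B)$ with finite kernel $C$ is bijective.
\end{lem}

\begin{proof}
Since $W$ is connected, $C$ is central. The ring $B$ is a product of local Artin rings with residue field $\Omega$, so $\bbg$ splits over $B$. Fix a split maximal torus with root homomorphisms $x_\alpha$. Fix an element $t$ of this torus with $\alpha(t)-1\in B^\times$ for all roots $\alpha$.

For $b\in B$, let $\tilde x_\alpha(b)\in W$ be the commutator of lifts of $t$ and of $x_\alpha(b/(\alpha(t)-1))$. It does not depend on the lifts, and it maps to $x_\alpha(b)$. The graph of $\tilde x_\alpha$ is constructible.

As $\bbg$ is simply connected, every element of the big cell of $\bbg(B)$ is uniquely of the form
\[
\prod_{\alpha<0}x_\alpha(b_\alpha)\prod_{\alpha\text{ simple}}w_\alpha(c_\alpha)w_\alpha(-1)\prod_{\alpha>0}x_\alpha(b_\alpha),
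\]
where $b_\alpha\in B$, $c_\alpha\in B^\times$ and $w_\alpha(c)=x_\alpha(c)x_{-\alpha}(-c^{-1})x_\alpha(c)$. Replacing each $x_\alpha$ by $\tilde x_\alpha$ gives a constructible set $D\subset W$ which maps bijectively onto the big cell. Then $\dim D=\dim W$, so $D$ contains a dense open set. But $zD\cap D=\emptyset$ for $1\neq z\in C$. Hence $C$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:local}]
Fix a nontrivial $k$-cocharacter $\lambda$ of $\bbg$, and let $\bbu$ be the unipotent radical of the associated parabolic subgroup. As a variety $\bbu$ is an affine space. Filtering it by the weights of $\lambda$ on the root groups gives a filtration as in Proposition~\ref{p:unip}.

{\it Step 1. The unipotent subgroup.} The group $U=\bbu(k)$ is nilpotent, of exponent a power of $p$. By (G3), its preimage in $\widehat G_v$ is the direct product of the kernel and a $p$-group. So $U$ has a unique homomorphic lift $u\mapsto\hat u$. This lift is continuous, since $\hat u$ is a fixed power of any preimage of $u$. By uniqueness it is compatible with conjugation by lifts of $\lambda(t)$.

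Proposition~\ref{p:unip} thus applies to $u\mapsto\hat\pi(\hat u)$. By Lemmas~\ref{l:dense} and~\ref{l:formal}, there are an admissible $B$ and a morphism $\Phi:\bbu(B)\to\GL_n(\Omega)$ with
\[
\hat\pi(\hat u)=\Phi(f(u)).
\]
For $\hat g\in\widehat G_v$ above $g$, put $\iota(\hat g)=(f(g),\hat\pi(\hat g))$. Let $W$ be the Zariski closure of $\iota(\widehat G_v)$ in $\bbg(B)\times\GL_n(\Omega)$.

{\it Step 2. For every open subgroup $O\subset\widehat G_v$, the set $\iota(O)$ is dense in $W$.} By the Noetherian property, there is a smallest group $W_0$ among the closures of the $\iota(O)$. It is normalized by $\iota(\widehat G_v)$. Each $\hat u$ has conjugates arbitrarily close to $1$, so $\iota(\hat u)\in W_0$. The conjugates of the elements $\hat u$ generate a subgroup which maps onto $G_v$. This subgroup is all of $\widehat G_v$, because $\widehat G_v$ is perfect. Hence $W_0=W$.

{\it Step 3. A slice.} We claim that $\Ad(G_v){\rm Lie}(\bbu)$ spans ${\rm Lie}(\bbg)$. The span is $\bbg$-invariant, as $G_v$ is Zariski dense. Over $\bar k$ it contains the root spaces of the highest root and of the highest short root, and hence all root spaces. It is an ideal, so it contains the derivatives of the coroots. These span the Lie algebra of the maximal torus, since $\bbg$ is simply connected. The claim follows.

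Let $d=\dim\bbg$. By the claim, there are $g_j\in G_v$ and $k$-morphisms $c_j:\mathbb A^1\to\bbu$ with $c_j(0)=1$ such that
\[
w(y_1,\ldots,y_d)=\prod_{j=1}^d g_jc_j(y_j)g_j^{-1}
\]
is \'etale at $0$. The induced map $B^d\to\bbg(B)$ is then \'etale at $0$, hence dominant. By Lemma~\ref{l:dense}, $f(G_v)$ is Zariski dense in $\bbg(B)$. This conclusion holds for every admissible jet algebra.

Lifting each factor of $w$ gives a continuous map $\hat w:k^d\to\widehat G_v$ with $\hat w(0)=1$. By the inverse function theorem, and since $\widehat G_v\to G_v$ is a local homeomorphism, $\hat w(k^d)$ contains an open subgroup. By Step 1 there is a morphism $\Psi:B^d\to\bbg(B)\times\GL_n(\Omega)$ with $\iota\circ\hat w=\Psi\circ f$. By Step 2 and Lemma~\ref{l:dense}, $W$ is the closure of $\Psi(B^d)$. So $W$ is connected, and $\dim W\leq d\dim B=\dim\bbg(B)$.

{\it Step 4. Conclusion.} The projection $W\to\bbg(B)$ is surjective, and by Step 3 its kernel is finite. By Lemma~\ref{l:sc} it is bijective. Hence $\hat\pi$ is trivial on the kernel of $\widehat G_v\to G_v$. The resulting representation $\pi$ is jet-regular by Lemma~\ref{l:formal}(2).

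Lemma~\ref{l:formal}(1) now gives $\pi=\sigma\circ f'$ for an admissible $(B',f')$ and a morphism of varieties $\sigma$. Since $f'(G_v)$ is dense in $\bbg(B')$, the map $\sigma$ is a homomorphism into the Zariski closure of $\pi(G_v)$.
\end{proof}

\section{Lyapunov idempotents and the basic lemma}\label{s:basic}

In this section $G$ acts on a standard probability space $(X,m)$, preserving $m$, and $c:G\times X\to\acal^\times$ is an integrable Borel cocycle. We assume one of the following:
\begin{itemize}
\item[(E1)] every $G_v$ acts ergodically;
\item[(E2)] $G$ acts ergodically, and every $\bbg_v$ has $k_v$-rank at least two.
\end{itemize}
By (G2), regular elements act ergodically. Also, every relative root group commutes with some $a\in A$ which acts ergodically. Indeed, the kernel of the root in $A$ contains a nontrivial element, and in case (E2) it contains an element with all components nontrivial.

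Let $\acal^\times$ act on $V=\acal$ by left multiplication. For a regular $a$, let $V^\chi(x)$ be the spaces in~\eqref{e:osel}.

\begin{basic}
There exist a finite dimensional $F$-algebra $R$, a continuous homomorphism $\pi:G\to R^\times$, and a measurable family of injective algebra homomorphisms $\eta_x:R\to\acal$ with the following properties. Write $\theta(g)r=\pi(g)r\pi(g)^{-1}$.
\begin{enumerate}
\item For all $g\in G$, all $r\in R$ and almost all $x$,
\begin{equation}\label{e:equiv}
\eta_{gx}(\theta(g)r)=c(g,x)\eta_x(r)c(g,x)^{-1}.
\end{equation}
\item For each regular $a$ there are orthogonal idempotents $P_\chi\in R$, with sum $1$ and fixed by $\theta(a)$, such that $V^\chi(x)=\eta_x(P_\chi)\acal$.
\item The slope spaces of $\theta(a)$ are $R^\psi=\bigoplus_{\chi'-\chi=\psi}P_{\chi'}RP_\chi$.
\end{enumerate}
\end{basic}

\subsection{The algebra $R$}
Let $\mcal$ be the algebra of measurable maps $X\to\acal$, modulo null sets. The group $G$ acts on it by the automorphisms
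\[
(g\phi)(gx)=c(g,x)\phi(x)c(g,x)^{-1}.
\]
Let $R\subset\mcal$ be the subalgebra of elements whose $G$-orbit spans a finite dimensional space. For the moment, $\theta$ denotes the action of $G$ on $R$.

\begin{lem}\label{l:eval}
The algebra $R$ is finite dimensional and $\theta$ is continuous. For almost every $x$, evaluation at $x$ is an injective homomorphism $\eta_x:R\to\acal$, and~\eqref{e:equiv} holds.
\end{lem}

\begin{proof}
Let $W\subset R$ be finite dimensional and $G$-invariant. The action of $G$ on $W$ is Borel, hence continuous. Choosing representatives of a basis defines evaluation maps $\eta_x:W\to\acal$ which satisfy~\eqref{e:equiv}. Thus $\ker\eta_{gx}=\theta(g)\ker\eta_x$. By Lemma~\ref{l:slope}(3), almost every $\ker\eta_x$ is $G$-invariant. By ergodicity it is almost everywhere equal to one subspace. The elements of this subspace vanish almost everywhere, so it is zero. Hence $\dim W\leq\dim\acal$, and we may take $W=R$.
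\end{proof}

The next argument is due to Margulis; compare~\cite[Ch.~VII, \S4]{Mar}.

\begin{lem}\label{l:finite}
Every element of $\mcal$ fixed by $A$ belongs to $R$.
\end{lem}

\begin{proof}
Let $W\subset\mcal$ be finite dimensional and $A$-invariant, and let $a\in A$ act ergodically. Suppose $T^1,\ldots,T^N:W\to\mcal$ are linearly independent maps which commute with $a$. Evaluation gives elements $T^j_x\in\Hom(W,\acal)$. The subspace of $F^N$ formed by the linear relations among them is an $a$-invariant function of $x$. So it is almost everywhere constant, and therefore zero. Thus $N\leq\dim W\cdot\dim\acal$.

Each element of the centralizer $Z_G(a)$ restricts to such a map on $W$. Hence $Z_G(a)W$ spans a finite dimensional space, and this space is again $A$-invariant.

An open dense set has square $G$. So by (G1), $G$ is a finite product of copies of $Z$ and of relative root groups. Consequently $G=Z_G(a_1)\cdots Z_G(a_l)$ for some $a_j\in A$ acting ergodically. Applying the previous paragraph $l$ times shows that $GW$ spans a finite dimensional space.
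\end{proof}

\subsection{The idempotents}
Fix a regular $a$. Right multiplication by a unit of $\acal$ does not change growth rates, and the units span $\acal$. So each $V^\chi(x)$ is a right ideal. The components $P_\chi(x)$ of $1$ are then orthogonal idempotents, and $V^\chi(x)=P_\chi(x)\acal$.

For $z\in A$ we have
\[
c(a^n,zx)c(z,x)=c(z,a^nx)c(a^n,x),
\]
and $\log\|c(z,a^nx)^{\pm1}\|=o(|n|)$ by integrability. Hence $c(z,x)V^\chi(x)=V^\chi(zx)$. This says that $P_\chi\in\mcal$ is fixed by $A$. By Lemma~\ref{l:finite}, $P_\chi\in R$.

\begin{lem}\label{l:weights}
We have $P_{\chi'}RP_\chi\subset R^{\chi'-\chi}$.
\end{lem}

\begin{proof}
The space $P_{\chi'}RP_\chi$ is $\theta(a)$-invariant. So it suffices to show that if it contains a nonzero $r\in R^\psi$, then $\psi=\chi'-\chi$. Fix a typical $x$, and put
\[
b_n=c(a^n,x),\qquad y_n=\eta_x(\theta(a)^{-n}r)\in P_{\chi'}(x)\acal P_\chi(x).
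\]
Since $\eta_x$ is injective, $\|y_n\|\asymp e^{-n\psi}$. By~\eqref{e:equiv},
\[
b_ny_n=\eta_{a^nx}(r)\,b_nP_\chi(x).
\]
By Poincar\'e recurrence, $\eta_{a^nx}(r)$ is bounded along a sequence $n\to+\infty$ and along a sequence $n\to-\infty$. On both sequences~\eqref{e:osel} gives $n(\chi'-\psi)\leq n\chi+o(|n|)$. Hence $\chi'-\psi=\chi$.
\end{proof}

Since $R=\bigoplus P_{\chi'}RP_\chi$, this gives the description of $R^\psi$ in part (3). In particular $R^\psi R^{\psi'}\subset R^{\psi+\psi'}$.

\begin{lem}\label{l:inner}
Every $\theta(g)$ is an inner automorphism of $R$.
\end{lem}

\begin{proof}
By (G1) and symmetry, it is enough to treat $u\in U^+(a)$. The elements $P'_\chi=\theta(u)P_\chi$ are orthogonal idempotents, and $P_\chi'\in P_\chi+R^{>0}$ by Lemma~\ref{l:slope}(1). Put
\[
r_u=\sum_\chi P'_\chi P_\chi\in1+R^{>0}.
\]
This element is invertible, and $r_uP_\chi=P'_\chi r_u$. So the automorphism $\alpha(r)=r_u^{-1}(\theta(u)r)r_u$ fixes every $P_\chi$. By Lemma~\ref{l:weights} it preserves every $R^\psi$. On the other hand $(\alpha-1)R^\psi\subset R^{>\psi}$, by Lemma~\ref{l:slope}(1) and the form of $r_u$. Therefore $\alpha=1$.
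\end{proof}

\begin{proof}[Proof of the Basic Lemma]
It remains to construct $\pi$. For $v\in\tcal$, consider the closed subgroup
\[
E_v=\{(g,r)\in G_v\times R^\times:\theta(g)\text{ is conjugation by }r\}.
\]
By Lemma~\ref{l:inner} and the open mapping theorem, it is a topological central extension of $G_v$. By (G3) we get a continuous homomorphism $\widehat G_v\to R^\times$ which induces $\theta|_{G_v}$. Apply Theorem~\ref{t:local}, with $\Omega=\bar F$, to the regular representation of $R$. It shows that this homomorphism descends to $\pi_v:G_v\to R^\times$.

Let $v\neq w$, $g\in G_v$ and $h\in G_w$. The commutator $[\pi_v(g),\pi_w(h)]$ is central in $R$. It is therefore multiplicative in $g$, and so it is trivial because $G_v$ is perfect. We may thus put $\pi=\prod_v\pi_v$.
\end{proof}

\section{Proof of Theorem~\ref{t:lattice}}

Let $X=G/\Gamma$, which satisfies (E1). With $\dcal$ as in (L2), the cocycle
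\[
c(h,g\Gamma)=\rho\bigl(\gamma(h\,d(g))\bigr)=\rho\bigl(\gamma(hg)\gamma(g)^{-1}\bigr)
\]
is integrable. Fix a regular element $a$.

\begin{lem}\label{l:bounded}
If $\|c(a^n,x)^{\pm1}\|=e^{o(n)}$ for almost all $x$, then $\rho(\Gamma)$ is bounded.
\end{lem}

\begin{proof}
We may replace $F$ by a finite extension. Choose $\Gamma'\subset\Gamma$ of finite index such that the Zariski closure $\bbh$ of $\rho(\Gamma')$ in $\GL(\acal)$ is connected. We may assume that $\acal$ has an $\bbh$-stable flag with absolutely irreducible quotients. The image $\bar\bbh$ of $\bbh$ acting on the sum of these quotients is reductive, and by (L1) it is semisimple. We may also assume that its adjoint group is a product of absolutely simple $F$-groups $\bbh_i$.

Suppose the image of $\Gamma'$ in some $\bbh_i(F)$ is unbounded. By (L3) it extends to a nontrivial continuous $\delta:G\to\bbh_i(F)$. Fix a faithful representation of $\bbh_i$. By Lemma~\ref{l:slope}(2), $\|\delta(a^n)\|$ grows exponentially.

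Let $\dcal_0\subset\dcal$ be bounded and of positive measure. By recurrence in $G/\Gamma'$, for almost every $g\in\dcal_0$ there are infinitely many $n>0$ with
\[
a^ng=d_n\gamma_n,\qquad d_n\in\dcal_0,\quad\gamma_n\in\Gamma'.
\]
Along these $n$, the norm $\|\delta(\gamma_n)\|$ grows exponentially. But the entries of $\delta(\gamma_n)$ are fixed polynomials in the entries of $\rho(\gamma_n)^{\pm1}=c(a^n,g\Gamma)^{\pm1}$. This contradicts the hypothesis.

So $\Gamma'$ has bounded image in $\prod_i\bbh_i(F)$. The map $\bar\bbh\to\prod_i\bbh_i$ is finite, so $\Gamma'$ preserves a lattice in each quotient of the flag. In a suitable basis, $\rho(\Gamma')$ is block triangular with integral diagonal blocks. After rescaling the blocks of the basis, finitely many generators of $\Gamma'$ and their inverses are integral. Hence $\rho(\Gamma')$ is bounded, and so is $\rho(\Gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lattice}]
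We argue by induction on $\dim\acal$. Let $R$, $\pi$, $\theta$ and $\eta_x$ be given by the Basic Lemma.

{\it Step 1. A constant embedding of $R$.} For $g\in G$, define a homomorphism $\eta^g:R\to\acal$ by
\[
\eta^g(r)=\rho(\gamma(g))^{-1}\eta_{g\Gamma}(\theta(g)r)\rho(\gamma(g)).
\]
By~\eqref{e:equiv}, for each $h$ we have $\eta^{hg}=\eta^g$ for almost all $g$. So $\eta^g$ is almost everywhere equal to one injective homomorphism $\eta$. Replacing $g$ by $g\gamma$ gives
\begin{equation}\label{e:gamma}
\eta(\theta(\gamma)r)=\rho(\gamma)\eta(r)\rho(\gamma)^{-1}\qquad\text{for all }\gamma\in\Gamma.
\end{equation}
Put $\pi_0=\eta\circ\pi$ and $\kappa_0(\gamma)=\pi_0(\gamma)^{-1}\rho(\gamma)$. By~\eqref{e:gamma}, $\kappa_0(\gamma)$ commutes with $\eta(R)$, which contains $\pi_0(G)$. Hence $\kappa_0$ is a homomorphism.

{\it Step 2. Suppose $\pi$ is nontrivial.} Then $\pi_0(G)$ is not abelian, so its centralizer $\acal_1$ is a proper subalgebra of $\acal$. By induction, $\kappa_0:\Gamma\to\acal_1^\times$ has a decomposition $\kappa_0=\pi_1\kappa$ in $\acal_1^\times$. Then $\rho=(\pi_0\pi_1)\kappa$ is the required decomposition.

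{\it Step 3. Suppose $\pi$ is trivial.} Then $\eta(R)$ commutes with $\rho(\Gamma)$ by~\eqref{e:gamma}, and $\eta_x=\eta$ almost everywhere. So each $V^\chi(x)=\eta(P_\chi)\acal$ is a constant, $\rho(\Gamma)$-invariant subspace. By (L1), the determinant of $\rho(\gamma)$ on this subspace has absolute value one. In view of~\eqref{e:osel}, this forces $\chi=0$. Thus~\eqref{e:osel} holds with $\chi=0$, uniformly on all of $\acal$. By Lemma~\ref{l:bounded}, $\rho(\Gamma)$ is bounded, and we take $\kappa=\rho$.
\end{proof}

\section{Proof of Theorem~\ref{t:cocycle}}

Here (E2) holds, and $G$ has property (T)~\cite[\S1.6]{BHV}. Let $R$, $\pi$ and $\eta_x$ be given by the Basic Lemma.

{\it Step 1. Splitting off $\pi$.} Put $\kappa_0(g,x)=c(g,x)\eta_x(\pi(g))^{-1}$. By~\eqref{e:equiv},
\[
\eta_{gx}(r)=\kappa_0(g,x)\eta_x(r)\kappa_0(g,x)^{-1},
\]
and it follows that $\kappa_0$ is a cocycle. The conjugation action of $\acal^\times$ on $\Hom_F(R,\acal)$ is algebraic, so its orbits are locally closed~\cite[Appendix]{BZ}. By \S\ref{s:coc}, we have $\eta_x(r)=\xi(x)\eta(r)\xi(x)^{-1}$ for a fixed embedding $\eta$ and a measurable $\xi$.

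Identify $R$ with $\eta(R)$, and let $L$ be the group of units of the centralizer of $R$ in $\acal$. Then $\kappa(g,x)=\xi(gx)^{-1}\kappa_0(g,x)\xi(x)$ takes values in $L$, and
\[
\xi(gx)^{-1}c(g,x)\xi(x)=\pi(g)\kappa(g,x).
\]
It remains to show that $\kappa$ is cohomologous, in $L$, to a cocycle with values in a compact subgroup. For $l\in L$ put $\langle l\rangle=\log\max(\|l\|,\|l^{-1}\|)$. This function is nonnegative and subadditive.

{\it Step 2. For regular $a$, we have $\langle\kappa(a^n,\cdot)\rangle/|n|\to0$ in measure.} Let $Q_\psi\in R$ be the idempotents which give the slope decomposition for left multiplication by $\pi(a)$. They are polynomials in $\pi(a)$, so they commute with the $P_\chi$. By~\eqref{e:slope}, $Q_{\psi'}RQ_\psi\subset R^{\psi'-\psi}$. Comparing with part (3) of the Basic Lemma, we see that $P_{\chi'}Q_{\psi'}RP_\chi Q_\psi=0$ unless $\chi'-\psi'=\chi-\psi$. Hence the elements
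\[
z_s=\sum_{\chi-\psi=s}P_\chi Q_\psi
\]
are central idempotents of $R$ with sum $1$. We have
\[
\kappa_0(a^n,x)\eta_x(z_s)=\sum_{\chi-\psi=s}c(a^n,x)\,\eta_x\bigl(P_\chi Q_\psi\pi(a)^{-n}\bigr).
\]
By~\eqref{e:slope} and~\eqref{e:osel}, this has norm at most $e^{ns+o(|n|)}$ almost everywhere.

The distribution of $\xi(a^nx)$ does not depend on $n$, and $\kappa(a^n,x)^{-1}=\kappa(a^{-n},a^nx)$. So for every $\varepsilon>0$, the inequalities
\begin{equation}\label{e:meas}
\|\kappa(a^n,x)z_s\|\leq e^{ns+\varepsilon|n|},\qquad\|\kappa(a^n,x)^{-1}z_s\|\leq e^{-ns+\varepsilon|n|}
\end{equation}
hold outside a set whose measure tends to $0$ as $|n|\to\infty$.

Suppose $z_s\neq0$, and let $\beta(g,x)$ be the logarithm of the absolute value of the determinant of $\kappa(g,x)$ on $z_s\acal$. By~\eqref{e:meas}, $\beta(a^n,\cdot)/n\to s\dim z_s\acal$ in measure. By property (T), the real cocycle $\beta$ is a coboundary~\cite[Thm.~9.1.1]{Zi}, so this limit is zero. Thus $z_0=1$, and~\eqref{e:meas} proves the assertion.

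{\it Step 3. For every compact $C\subset G$ and every $\varepsilon>0$,}
\begin{equation}\label{e:subexp}
\sup_{g\in C^n}m\{x:\langle\kappa(g,x)\rangle>\varepsilon n\}\to0\qquad\text{as }n\to\infty.
\end{equation}
Choose regular elements $a_1,\ldots,a_r$ which generate a subgroup of finite index in $A$. By the Cartan decomposition, there are a compact set $C_0$ and a constant $M$ such that each $g\in C^n$ lies in $C_0a_1^{n_1}\cdots a_r^{n_r}C_0$ for some $|n_i|\leq Mn$. The cocycle identity and the invariance of $m$ reduce~\eqref{e:subexp} to the same estimate for these $r+2$ factors. For the powers of $a_i$ it follows from Step 2. For elements of $C_0$ it holds because a Borel cocycle is continuous in measure as a function of $g$.

{\it Step 4. Conclusion.} We use the familiar principle that a spectral gap forces exponential growth. Give $L$ a left Haar measure. As $L$ is the unit group of an algebra, this measure is additive Haar measure divided by the modulus of left multiplication. So the set $L_T=\{l:\langle l\rangle\leq T\}$ has volume $O(e^{NT})$ for some $N$.

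Let $G$ act on $X\times L$ by $g(x,l)=(gx,\kappa(g,x)l)$. Suppose that $L^2(X\times L)$ has no nonzero invariant vector. By property (T), some probability measure $\nu$, supported on a compact set $C$, acts on this space with norm $\lambda<1$. Apply $\nu^{*n}$ to the indicator function of $X\times L_1$, and pair the result with the indicator function of $X\times L_{\varepsilon n+1}$. By~\eqref{e:subexp} the pairing tends to ${\rm vol}(L_1)>0$. By the Cauchy--Schwarz inequality it is $O(\lambda^ne^{N\varepsilon n/2})$. For small $\varepsilon$ this is a contradiction.

So there is a nonzero invariant vector. By ergodicity it gives a measurable map $\Phi$ from $X$ to the unit sphere of $L^2(L)$ with $\Phi(gx)=\kappa(g,x)\Phi(x)$. Matrix coefficients of the regular representation vanish at infinity. Hence $L$ acts on this sphere with closed orbits and compact stabilizers. The cocycle reduction lemma of \S\ref{s:coc} completes the proof.\qed

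\section{The arithmetic case}

We now prove Theorem~\ref{t:arith}, and return to its notation. Let $\tcal$ be the set of $v\in S$ at which $\bbg$ is isotropic, and put $G_v=\bbg(K_v)$. By reduction theory and strong approximation~\cite[Ch.~I, \S3 and Ch.~II, \S6]{Mar}, $\Gamma$ is an irreducible lattice in $G=\prod_{v\in\tcal}G_v$.

A uniformizer chosen in $K$ generates $K_v$ over $K_v^q$. Hence $K_v=K\otimes_{K^q}K_v^q$. So a jet algebra of $K_v$ is also a jet algebra of $K$, by restriction of $f$.

\begin{lem}\label{l:global}
Let $\acal$ be a finite dimensional algebra over a field $E$ of characteristic $p$, and let $\rho:\Gamma\to\acal^\times$ be a homomorphism. Then there exist
\begin{itemize}
\item an algebraically closed extension $\Omega'$ of $E$, and a jet algebra $(B,f)$ of $K$ over $\Omega'$,
\item a morphism of algebraic groups $\sigma:\bbg(B)\to(\acal\otimes\Omega')^\times$, and
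\item a homomorphism $\kappa:\Gamma\to(\acal\otimes\Omega')^\times$ whose image is finite and commutes with the image of $\sigma$,
\end{itemize}
such that $\rho=(\sigma\circ f)\kappa$.
\end{lem}

\begin{proof}
We use induction on $\dim\acal$. If $\rho(\Gamma)$ is finite, take $\kappa=\rho$. Suppose it is infinite. The conclusion persists when $\Omega'$ is enlarged, and any two extensions of a field lie in a common one. Since $\Gamma$ is finitely generated, we may therefore assume that $E$ is finitely generated.

A finitely generated periodic linear group is finite, so some $\rho(\gamma)$ has infinite order. In characteristic $p$, this means that it has an eigenvalue $t$ which is not a root of unity. By~\cite[Lemma 4.1]{Ti}, the field $E(t)$ embeds in a local field $F$ with $|t|\neq1$. Then $\rho(\Gamma)$ is unbounded in $(\acal\otimes F)^\times$. Theorem~\ref{t:lattice} gives $\rho=\pi\kappa_0$ with $\pi$ nontrivial.

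Apply Theorem~\ref{t:local}, over $\bar F$, to each $\pi|_{G_v}$. We get $\pi|_{G_v}=\sigma_v\circ f_v$, where the image of $\sigma_v$ lies in the Zariski closure of $\pi(G_v)$. These images commute with one another and with $\kappa_0(\Gamma)$. Their product is therefore a morphism $\sigma_0:\bbg(B_0)\to(\acal\otimes\bar F)^\times$, for a jet algebra $(B_0,f_0)$ of $K$, and $\pi=\sigma_0\circ f_0$ on $\Gamma$.

The image of $\sigma_0$ is not abelian. So its centralizer $\acal_1$ is a proper subalgebra of $\acal\otimes\bar F$, and $\kappa_0(\Gamma)\subset\acal_1^\times$. Induction gives $\kappa_0=(\sigma_1\circ f_1)\kappa$ in $\acal_1\otimes\Omega'$ for some $\Omega'\supset\bar F$. Extend $B_0$ and $\sigma_0$ to $\Omega'$, and take $B=B_0\times B_1$ and $\sigma=\sigma_0\sigma_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:arith}]
Lemma~\ref{l:global} gives the assertion over some $\Omega'\supset\Omega$, with data $q$, $\tau_i$, $\sigma$ and $\kappa$. It remains to descend to $\Omega$.

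Choose a ring $\ocal\subset K$ of $S'$-integers, with $S'$ finite, so large that $\bbg$ extends to a smooth affine $\ocal$-group, $\Gamma\subset\bbg(\ocal)$, and $\ocal$ is free over $\ocal^q$. Put $\bbh=\rcal_{\ocal/\ocal^q}(\bbg)$, so that $\Gamma\subset\bbh(\ocal^q)$. There is a finitely generated $\Omega$-subalgebra $\Lambda\subset\Omega'$ which contains every $\tau_i(\ocal^q)$ and over which the following are defined:
\begin{itemize}
\item the homomorphism $\sigma:\prod_i\bbh\times_{\tau_i}\Lambda\to\GL_n$, and
\item the finite group $\kappa(\Gamma)$, which commutes with $\sigma$.
\end{itemize}
Apply an $\Omega$-algebra homomorphism $\Lambda\to\Omega$ to the identity $\rho=(\sigma\circ f)\kappa$. This leaves $\rho$ unchanged, and replaces $\tau_i$ by ring homomorphisms $\tau_i':\ocal^q\to\Omega$.

The injective $\tau'_i$ extend to $K^q$, and the corresponding factors define a standard representation $\pi$ of $\bbg(K)$. A noninjective $\tau_i'$ has finite image, so the corresponding factor has finite image on $\Gamma$. Such a factor commutes with the other factors and with $\kappa$, and we absorb it into $\kappa$.
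\end{proof}

\end{document}
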